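# Total positivity of polynomial splitting measures

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathrm{PConf}_n$ denote ordered configuration space, and consider the graded $S_n$-representations
$$A_n^k=H^k(\mathrm{PConf}_n(\mathbb C)),\qquad B_n^k=H^k(\mathrm{PConf}_n(\mathbb C)/\mathbb C^\times),\qquad C_n^k=H^{2k}(\mathrm{PConf}_n(\mathbb R^3)).$$
The letters follow [MMPR]. Our $B_n^k$ is called $A_n^k$ in [HL].

Put $\phi_j(t)=\sum_{a\mid j}\mu(a)t^{j-j/a}$. For $\varepsilon=\pm1$ and $\pi\in S_n$ with $m_j$ cycles of length $j$, put
$$P^\varepsilon_\pi(t)=\prod_j\prod_{i=0}^{m_j-1}\bigl(\phi_j(t)+\varepsilon\,ij\,t^j\bigr).$$
For $n\ge2$, the splitting measure $\nu^*_{n,z}$ is given by $n!\,\nu^*_{n,1/t}(\pi)=P^-_\pi(t)/(1-t)$. At a prime power $z$ it is the distribution of factorization types of squarefree monic polynomials of degree $n$ over $\mathbb F_z$. The analogous measure for all monic polynomials is $P^+_\pi(1/z)/n!$.

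### Previous results

We use the identities
$$P^-_\pi=\sum_k \operatorname{tr}(\pi|A_n^k)(-t)^k,\qquad \frac{P^-_\pi}{1-t}=\sum_k \operatorname{tr}(\pi|B_n^k)(-t)^k,\qquad P^+_\pi=\sum_k \operatorname{tr}(\pi|C_n^k)t^k. \tag{1}$$
The first is due to Lehrer [L, Theorem 5.5]. The second is the main theorem of Hyde and Lagarias [HL, Theorem 1.2]. The third is Hyde's theorem [Hy], proved geometrically by Petersen and Tosteson [PT].

The Hyde–Lagarias theorem shows that every *elementary* symmetric function of the $n-2$ zeros of $z^{n-2}\nu^*_{n,z}(\pi)$ is a character of $S_n$, as a function of $\pi$. (We count $0$ as a character.)

More positivity has been conjectured. A graded representation $V$ is *strongly equivariantly log-concave* if $V^i\otimes V^l$ embeds in $V^j\otimes V^k$ whenever $i\le j\le k\le l$ and $i+l=j+k$.

- Gedeon, Proudfoot and Young [GPY, Conjecture 5.3] conjectured this for $A_n$.
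- Matherne, Miyata, Proudfoot and Ramos [MMPR, Conjecture 1.6 and Theorem 1.7] conjectured it also for $B_n$, $C_n$ and two further families. They proved it by computer for $A_n,B_n,C_n$ when $i+l\le14$.
- Homan [Ho] reached $i+l\le19$ for $A_n$ and $C_n$. He conjectured that, in all degrees, the embeddings exist as maps of $\mathrm{FI}^\sharp$-modules.

These are the best previous results I know of.

### New results

Following Sam and VandeBogert [SV], call $V$ *totally positive* if every minor of the Toeplitz matrix $([V^{j-i}])_{i,j}$, computed in the representation ring, is the class of a representation.

**Theorem 1.** For every $n\ge2$, the graded $S_n$-representations $A_n$, $B_n$ and $C_n$ are totally positive. In particular, every Schur function of the zeros of $z^{n-2}\nu^*_{n,z}(\pi)$ is a character of $S_n$.

The $1\times1$ minors give the positivity found in [HL] and [Hy]. The $2\times2$ minors settle the log-concavity conjectures for these three families.

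**Theorem 2.** The representations $A_n$, $B_n$ and $C_n$ are strongly equivariantly log-concave, for all $n$ and in all degrees. For $A$ and $C$, the embeddings exist as maps of $\mathrm{FI}^\sharp$-modules.

We do not treat the other two families of [MMPR], or their conjectures for general matroids.

The proof takes the plethystic logarithm of the generating function of the minors. This logarithm is supported on rectangular cycle types, and we show that the identity term dominates the others in the Schur order. No computer calculation is needed.

## 2. The Schur order

We use symmetric functions in $t=(t_1,t_2,\dots)$ and allow infinite sums of homogeneous components. Our notation is as follows.

- $f\le f'$ means that $f'-f$ has nonnegative Schur coefficients.
- $|f|$ is obtained by taking absolute values of the Schur coefficients. Thus $|ff'|\le|f||f'|$.
- $[f]_N$ is the part of degree $N$, $\bar f=f(-t)$, and $\psi_df=f(t_1^d,t_2^d,\dots)$.
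- The *width* of $f$ is its degree in $t_1$, that is, the largest $\alpha_1$ for which $s_\alpha$ occurs in $f$.
- $\mathsf b_q(N)=e_{i_1}\cdots e_{i_q}$, where the indices are nonnegative, sum to $N$, and differ by at most one.

We need two standard facts.

**(S1)** A product of at most $q$ elementary symmetric functions, of total degree $N$, is $\le\mathsf b_q(N)$. This follows from $e_ae_b\le e_{a-1}e_{b+1}$ for $a\ge b+2$. Since $s_\alpha\le e_{\alpha'}$, we also have $|f|\le\mathsf b_q(N)$ whenever $f$ has degree $N$, width at most $q$, and Schur coefficients in $\{0,\pm1\}$.

**(S2)** $|\psi_ds_\alpha|\le s_\alpha^d$. To see this, expand $p_d$ and $p_1^d$ in Schur functions and substitute $s_\alpha$ plethystically.

For a finitely supported sequence $\gamma$ of nonnegative integers, let $s_\gamma=\det(h_{\gamma_i-i+j})$. This is either $0$ or $\pm s_\alpha$, where $\{\alpha_i-i\}=\{\gamma_i-i\}$.

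For a word $\mathbf w$ in the positive integers, let $S_{\mathbf w}$ be the sum of $s_\gamma$ over all $\gamma$ whose nonzero entries read $\mathbf w$. For $b\ge0$, let $S_{b;\mathbf w}$ be the sum over all $\gamma$ with $\gamma_1=b$ whose later nonzero entries read $\mathbf w$. Part (a) below is a form of the special rim hook rule [ER].

**Lemma 3.**

(a) $S_{\mathbf w}$ and $S_{b;\mathbf w}$ have Schur coefficients in $\{0,\pm1\}$. If $\lambda$ is the decreasing rearrangement of $\mathbf w$, then $|S_{\mathbf w}|\le e_{\lambda'}$.

(b) Let $\phi=\sum\phi^{(i)}t^i$ with $\phi^{(0)}=1$, and put $\phi^{(\mathbf w)}=\prod_i\phi^{(w_i)}$. Then $\prod_i\phi(t_i)=\sum_{\mathbf w}\phi^{(\mathbf w)}S_{\mathbf w}$. If $\phi=(1-t)Q$, then
$$\prod_iQ(t_i)=\sum_{b,\mathbf w}Q^{(b)}\phi^{(\mathbf w)}S_{b;\mathbf w}.$$

*Proof.* (a) Suppose $s_\gamma=\pm s_\alpha$, and let $k$ be the last index with $\gamma_k>0$. Then $-k$ is the least integer missing from $\{\alpha_i-i\}$. So $\alpha$ determines $k$, and $\mathbf w$ determines $\gamma_k$. Replacing $\gamma_k$ by $0$ and inducting shows that $\alpha$ and $\mathbf w$ determine $\gamma$. Also, $S_{b;\mathbf w}$ is a subsum of some $S_{\mathbf w'}$. This proves the first claim.

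The sum $\sum_{i\le k}(\alpha_i-i)$ is a sum of $k$ of the numbers $\gamma_i-i$. Hence $\lambda$ dominates $\alpha$, and $s_\alpha$ occurs in $e_{\lambda'}$.

(b) In $r$ variables, multiply the product by $\det(t_i^{r-j})$ and expand by columns. For the second formula, first use column operations to replace $t^{r-j}$ by $(1-t)t^{r-j}$ for every $j\ge2$. ∎

Put
$$G(x)=\sum_ke_kx^k,\quad \nabla=G(1),\quad W=\nabla-1,\quad \Delta=\bar\nabla=\prod_i(1-t_i),\quad \mathcal Q_d=\psi_d\Delta/\Delta.$$
Lemma 3 with $\phi=1-t^d$ recovers the known fact [Gr] that $\mathcal Q_d$ has Schur coefficients $0,\pm1$. Thus
$$|[\mathcal Q_d]_N|\le\mathsf b_{d-1}(N).\tag{2}$$
Finally, let $\Omega_0=1$ and $\Omega_k=\sum_{i\ge0}s_{(k,1^i)}$ for $k\ge1$. Pieri's rule gives
$$\Omega_k+\Omega_{k+1}=h_k\nabla,\qquad (-1)^k\bar\Omega_k=1-\Delta(h_0+\dots+h_{k-1}).\tag{3}$$

## 3. The plethystic logarithm

Use a second alphabet $X$ for Frobenius characteristics, and set
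$$\Phi^\varepsilon=\sum_{n\ge0}\Phi_n^\varepsilon,\qquad \Phi^\varepsilon_n=\frac1{n!}\sum_{\pi\in S_n}p_\pi(X)\prod_iP^\varepsilon_\pi(t_i).$$
Call $f(t;X)$ *$\varepsilon$-positive* if $f(\varepsilon t;X)$ is a nonnegative integer combination of the products $s_\alpha(t)s_\lambda(X)$.

If $a_0=1$, the coefficient of $s_\alpha$ in $\prod_i\sum_ka_kt_i^k$ is $\det(a_{\alpha_i-i+j})$. By the Littlewood–Richardson rule, every Toeplitz minor is a nonnegative integer combination of these determinants. So, by (1), Theorem 1 says that $\Phi^\varepsilon$ is $\varepsilon$-positive and that $\Phi_n^-/\Delta$ is $(-)$-positive for $n\ge2$.

Let $\operatorname{Exp}f=\sum_kh_k[f]=\exp\sum_d\psi_df/d$, with $\psi_d$ acting on both alphabets. This operation preserves $\varepsilon$-positivity, since it describes a free (super)commutative algebra. Write
$$\Phi^\varepsilon=\operatorname{Exp}\sum_{n\ge1}K_n^\varepsilon,$$
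where $K_n^\varepsilon$ has degree $n$ in $X$. The $K_n^\varepsilon$ have integer Schur coefficients, and $K_1^\varepsilon=p_1(X)$.

To compute them, take a general series $f(x)=\sum f_bx^b$ and put
$$F=\sum_m f(0)f(1)\cdots f(m-1)\frac{y^m}{m!},\qquad \theta=y\frac{d}{dy},\qquad Y=\theta\log F.$$
From $\theta F=yf(\theta)F$ we obtain
$$Y=y\,f(\theta+Y)\cdot1.\tag{4}$$
By induction on $m$,
$$[y^m]Y=f_0\sum_\beta\kappa_\beta f_{\beta_1}\cdots f_{\beta_{m-1}},\qquad \kappa_\beta\in\mathbb Z_{\ge0}.$$
Here $\beta$ runs over weakly decreasing $(m-1)$-tuples of nonnegative integers with $g(\beta):=|\beta|-m+1\ge0$. The last inequality holds because $f_b$ in (4) is accompanied by at most $b$ factors $Y$. Define
$$c_{m,g}=\sum_{g(\beta)=g}\kappa_\beta e_\beta,\qquad c_m=\sum_gc_{m,g}.$$
Thus $Y=\sum c_my^m$ when $f=G$. In particular $c_1=1$ and $c_2=W$. (These series are generating functions for connected weighted Hurwitz numbers; compare [GH].)

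Put $E_{j,b}=[x^b]\prod_i(\phi_j(t_i)+xt_i^j)$ and $E_{j,\beta}=\prod_iE_{j,\beta_i}$. The series $\Phi^\varepsilon$ is the product over $j$ of the series $F$ with $y=p_j(X)$ and $f_b=\varepsilon^bj^{b-1}E_{j,b}$. Applying $\operatorname{Exp}^{-1}=\sum_a\frac{\mu(a)}a\psi_a\log$ gives
$$K_n^\varepsilon=\frac1n\sum_{dm=n}w_d\,p_d(X)^m,\qquad w_d=\sum_\beta\kappa_\beta\varepsilon^{|\beta|}\sum_{j\mid d}\mu(d/j)\,j^{g(\beta)}\,\psi_{d/j}(E_{j,0}E_{j,\beta}).\tag{5}$$
In particular $w_1=c_n(\varepsilon t)$, and $K_n^\varepsilon$ has width at most $n-1$.

Fix $n=dm$ with $d\ge2$. A *letter* is a squarefree divisor $a>1$ of $d$. Its *size* is $d-d/a$, which lies in $[d/2,d-1]$. By Lemma 3, $\psi_{d/j}E_{j,b}=\sum\pm S_{\mathbf w}$. The sum is over words with $b$ entries equal to $d$ whose other entries are sizes of letters dividing $j$. The sign is $\prod\mu(a)$, taken over these letters.

If the letters in a term of (5) have least common multiple $a^*$, then summing over $j$ multiplies that term by
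$$\sum_{a^*\mid j\mid d}\mu(d/j)j^g=d^g\prod_{p\mid d/a^*}(1-p^{-g})\in[0,d^g].\tag{6}$$
Terms with $g\ge1$, or with at least two letters, have degree at least $n$. For $g=0$, (6) vanishes unless $a^*=d$. Hence $w_d$ vanishes in degrees below $n-1$, and
$$[\varepsilon^{m-1}w_d]_{n-1}=\mu(d)\sum_{g(\beta)=0}\kappa_\beta\sum S_{\mathbf w_0}S_{\mathbf w_1}\cdots S_{\mathbf w_{m-1}}.\tag{7}$$
The inner sum is over the $2m-1$ ways to insert one entry $d-1$ into one of the words $\emptyset,(d^{\beta_1}),\dots,(d^{\beta_{m-1}})$.

## 4. Lower bounds for the identity term

Let $\Gamma(x)=\sum_{k\ge1}e_kx^{k-1}$.

**Lemma 4.** We have $c_n=W^{n-1}+\nabla\hat c_n$, where $\hat c_n$ has nonnegative coefficients in the $e$-basis. For $n\ge2$,
$$\hat c_n\ge\Gamma(2)\cdots\Gamma(n-1)-W^{n-2}.\tag{8}$$
For $1\le m\le n-2$ we have $\hat c_n\ge c_m\Xi_m$, where $\omega_M=\min(2(M-m),M-1)$ and
$$\Xi_m=\sum_{M=m+1}^{n-1}\frac{\omega_M}{M}\,e_1^{M-m-1}\bigl(\Gamma(M)-e_1\bigr)\prod_{i=M+1}^{n-1}\Gamma(i).$$

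*Proof.* Take $f=G$. Put $D=\theta+Y$ and $V=y/(1-Wy)$, and define $Z=\sum\hat c_ny^n$ by $Y=V+\nabla Z$. Equation (4) reads $Y=y+y\Gamma(D)Y$.

Write $\Gamma(x)=W+\Gamma_2(x)(x-1)$, where $\Gamma_2(x)=\sum_{k\ge2}e_k(1+x+\dots+x^{k-2})$. We have $V=y+yWV$ and $(D-1)V=\nabla V(V+Z)$. Therefore
$$Z=y\,\Gamma(D)Z+y\,\Gamma_2(D)(V^2+VZ).\tag{9}$$
This proves $e$-positivity by induction. It also gives
$$\hat c_{M+1}\ge\Gamma(M)\hat c_M+(\Gamma(M)-W)W^{M-2}\qquad(M\ge2),$$
which implies (8).

For $k\ge2$ we have $D^{k-1}Z\ge\theta^{k-1}Z+\theta^{k-2}(VZ)$. So (9) also gives
$$\hat c_{M+1}\ge\Gamma(M)\hat c_M+\frac{\Gamma(M)-e_1}{M}\,[y^M](V^2+2VZ).\tag{10}$$
In particular $\hat c_{i+1}\ge W\hat c_i$. Hence, for $M>m$,
$$[y^M](V^2+2VZ)=(M-1)W^{M-2}+2\sum_{i<M}\hat c_iW^{M-1-i}\ge\omega_M(W^{m-1}+\hat c_m)e_1^{M-m-1}.$$
Iterating (10) from $M=m+1$ gives
$$\hat c_n\ge W\hat c_m\prod_{i=m+1}^{n-1}\Gamma(i)+(W^{m-1}+\hat c_m)\Xi_m.$$
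The product is $\ge\Xi_m$, and $c_m=W\hat c_m+W^{m-1}+\hat c_m$. ∎

By (3), $W^{n-1}=\Omega_{n-1}+\nabla\sum_{k=1}^{n-2}W^{n-2-k}(\Omega_k-h_k)$. Thus we may write
$$c_n=\Omega_{n-1}+\nabla c_n^*,\qquad \hat c_n\le c_n^*\le c_n.\tag{11}$$
Here $c_1^*=c_2^*=0$. In general, $c_n^*$ lies in degrees $\ge n-1$ and has width at most $n-2$.

## 5. Reduction to one inequality

For $n=dm$ with $d\ge2$, define
$$v_g=\Delta^{-1}\sum_{g(\beta)=g}\kappa_\beta\sum_{j\mid d,\ j>1}\mu(d/j)j^g\psi_{d/j}(E_{j,0}E_{j,\beta}),\qquad \tau_g=\mu(d)\psi_dc_{m,g},$$
$$u=\mu(d)\,\mathcal Q_d\,\psi_d\bigl((-1)^{m-1}\overline{c_m^*}-h_0-\dots-h_{m-2}\bigr).$$
By (5), $\varepsilon^{m-1}w_d=\sum_g\varepsilon^g(\Delta v_g+\tau_g)$. By (3) and (11), $\sum_g(-1)^g\tau_g=\mu(d)+\Delta u$.

For $g\ge1$, both $v_g$ and $\tau_g$ lie in degrees $\ge n$. Since $w_d$ lies in degrees $\ge n-1$, it follows that
$$[u+v_0]_N=[\varepsilon^{m-1}w_d]_N-\mu(d)h_N\qquad(N\le n-1).\tag{12}$$
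Using (3) again, we obtain
$$\varepsilon^{m-1}w_d=(-1)^{n-1}\mu(d)\bar\Omega_{n-1}+\Delta\Bigl([u+v_0]_{\ge n-1}+\sum_{g\ge1}\varepsilon^gv_g\Bigr)+(1+\varepsilon)\sum_{g\text{ odd}}\tau_g.\tag{13}$$
Put
$$R_d=\bigl|[u+v_0]_{\ge n-1}\bigr|+\sum_{g\ge1}|v_g|+2\sum_{g\text{ odd}}|\tau_g|.$$

**Proposition 5.** For every $n\ge2$, we have $\displaystyle\sum_{d\mid n,\ d>1}R_d\le c_n^*$.

We prove this in Sections 6 and 7. First we deduce the theorems. We use the fact that the coefficient of $s_\lambda(X)$ in $p_d^m$ is $\chi^\lambda(d^m)$, whose absolute value is at most $\chi^\lambda(1^n)$.

**Proof of Theorem 1 for $C_n$.** Take $\varepsilon=1$ and $n\ge2$. We show by induction on $|\alpha|$, for all $n$ at once, that $[s_\alpha(t)]K_n^+$ is Schur positive.

If $\alpha$ is not of the form $(n-1,1^i)$, then (11), (13) and Proposition 5 give
$$[s_\alpha]w_1=[s_\alpha]\nabla c_n^*\ge\sum_{d>1}[s_\alpha]\nabla R_d\ge\sum_{d>1}|[s_\alpha]w_d|.$$
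This suffices by (5).

Now let $\alpha=(n-1,1^i)$. The difference $\Phi_n^+-K_n^+$ has width at most $n-2$. Expanding the Toeplitz determinant along its first row shows that $[s_\alpha]K_n^+=[s_\alpha]\Phi_n^+$ is the Kronecker product of $\operatorname{ch}C_n^{n-1}$ with $[s_{(1^i)}]\Phi_n^+$. The latter is positive by induction, since $i<|\alpha|$.

So all $K_n^+$ are positive, and hence so is $\Phi^+$.

**Proof for $A_n$.** For $\varepsilon=-1$, equations (5), (11), (13) and Proposition 5 give
$$K_n^-=\ell_n(X)\,\bar\Omega_{n-1}+\Delta K_n^*.\tag{14}$$
Here $\ell_n$ does not depend on $t$. The series $K_n^*(-t;X)$ has nonnegative Schur coefficients and involves only those $s_\alpha(t)$ that occur in $c_n^*$.

In particular $K_n^*$ vanishes in one variable $t$, so
$$\sum_{n,k}\operatorname{ch}(A_n^k)(-t)^k=\operatorname{Exp}\sum_n\ell_n\,(-t)^{n-1}.\tag{15}$$
Thus $\ell_n=\operatorname{ch}A_n^{n-1}$, and $K_n^*$ has integer coefficients. By (14), $K_n^-$ is $(-)$-positive, and hence so is $\Phi^-$.

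**Proof for $B_n$.** Work in $r\ge1$ variables. Let $\mathcal E=\bigwedge\mathbb C^r$, a Hopf superalgebra with odd primitive generators. Consider finite-dimensional polynomial $GL_r$-equivariant $\mathcal E$-modules, with parity given by degree. They form a symmetric monoidal category. Its projective objects are the free modules $\mathcal E\otimes U$, and these form a tensor ideal. The *stable category* is the quotient by maps that factor through projectives.

Let $O_k$ be the $k$th syzygy of $\mathbb C$ in its minimal resolution $\mathcal E\otimes\operatorname{Sym}^\bullet\mathbb C^r$. It has no free summand. By (3), its supercharacter is $\bar\Omega_k$, while that of $\mathcal E$ is $\Delta$.

Schanuel's lemma gives $O_k\cong O_1^{\otimes k}$ in the stable category. For super-symmetric squares there is an exact sequence
$$0\to\operatorname{Sym}^2O_1\to\operatorname{Sym}^2\mathcal E\to\mathcal E\to0.$$
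It splits, so $\operatorname{Sym}^2O_1$ is projective. Hence the swap on $O_1\otimes O_1$ equals $-1$ in the stable category, as it does for an odd line.

By (14), $K_j^-$ is the supercharacter of an $S_j$-equivariant module $(A_j^{j-1}\otimes O_{j-1})\oplus(\text{free})$. So $\Phi^-$ is the supercharacter of the free twisted commutative algebra on these modules.

In the stable category, this algebra is computed exactly as in (15), with $O_1$ in place of the odd line. Its $S^\lambda$-multiplicity space, for $\lambda\vdash n$, is therefore stably isomorphic to $\bigoplus_k\operatorname{Hom}_{S_n}(S^\lambda,A_n^k)\otimes O_k$. The latter module has no free summand. By Krull–Schmidt,
$$\Phi_n^-=\sum_k\operatorname{ch}(A_n^k)\,\bar\Omega_k+\Delta\Psi_n$$
with $\Psi_n$ $(-)$-positive.

For $n\ge2$, (1) gives $A_n^k\cong B_n^k\oplus B_n^{k-1}$. By (3),
$$\Phi_n^-/\Delta=\sum_k\operatorname{ch}(B_n^k)\,\bar h_k+\Psi_n,$$
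which is $(-)$-positive. Since $r$ is arbitrary, Theorem 1 follows. ∎

**Proof of Theorem 2.** The class $[V^j][V^k]-[V^i][V^l]$ is zero or a $2\times2$ Toeplitz minor. This gives the first claim.

By [CEF, Theorem 4.1.5], the category of $\mathrm{FI}^\sharp$-modules is equivalent to the category of sequences of $S_n$-representations. Passing from a sequence to its $\mathrm{FI}^\sharp$-module multiplies the Frobenius characteristic by $\operatorname{Exp}(p_1(X))$.

So the sequence attached to $A^j\otimes A^k$ (for $\varepsilon=-1$) or $C^j\otimes C^k$ (for $\varepsilon=1$) is given by the coefficient of $(\varepsilon t_1)^j(\varepsilon t_2)^k$ in $\operatorname{Exp}\sum_{n\ge2}K_n^\varepsilon$. This series is $\varepsilon$-positive. In every $s_\alpha(t_1,t_2)$, the coefficient of $t_1^jt_2^k$ is at least that of $t_1^it_2^l$. The second claim follows. ∎

## 6. Upper bounds for the other terms

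Let $n=dm\ge3$ with $d\ge2$, and put $q=n-m-1$. Let $\sigma$ be the number of letters and $\delta$ their least size.

We bound $R_d$ by the products $c_{m,g}\mathsf b_q(q+k)$, which have degree $n-2+g+k$. Put
$$k'=k+d-2-(d-1)g,\qquad l=\lfloor k'/\delta\rfloor.$$
Call $(g,k)$ *admissible* if $g\ge0$, $g+k\ge2$ and $k'\ge0$, and if moreover $g=0$ when $m=1$. An admissible pair either equals $(1,1)$ or has $k\ge2$. Set $U(1,1)=d$, and for $k\ge2$ set
$$U(g,k)=\begin{cases}2^g\dbinom{2m-3+k}{k-g},&d=2,\\[2mm] d^g\sigma^{l+1}\dbinom{2m-2+g+l}{l},&d\ge3.\end{cases}$$

**Lemma 6.** We have
$$[R_d]_{n-1}\le\mu(d)^2\bigl((2m-1)\,c_{m,0}\mathsf b_q(q+1)+m\,\mathsf b_{n-2}(n-1)\bigr).\tag{16}$$
In degrees $\ge n$ the following bounds hold, with sums taken over admissible pairs:
$$|v_g|\le\sum_kU(g,k)\,c_{m,g}\mathsf b_q(q+k),\tag{17}$$
$$|\tau_g|\le\mu(d)^2c_{m,g}\mathsf b_q(q+k),\quad\text{where }k=(d-1)(g-1)+1,\tag{18}$$
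$$|u|\le\mu(d)^2\Bigl(\sum_{g,k}c_{m,g}\mathsf b_q(q+k)+(m-1)\sum_{N\ge n}\mathsf b_{n-2}(N)\Bigr).\tag{19}$$
If $m=1$, then $u=0$, and $\tau_g=0$ for $g\ge1$.

*Proof of (17).* For $j>1$,
$$\frac{\phi_j(t^{d/j})}{1-t}=-\sum_{a_0\mid j,\ a_0>1}\mu(a_0)\sum_{0\le b<d-d/a_0}t^b.$$
By Lemma 3(b) and (6), the contribution of $\beta$ to $v_g$ is $\kappa_\beta$ times a combination of terms $S_{b;\mathbf w_0}S_{\mathbf w_1}\cdots S_{\mathbf w_{m-1}}$. The terms are indexed by $(a_0,b,\mathbf w_0,\dots,\mathbf w_{m-1})$, and their coefficients have absolute value at most $d^g$.

The first factor has width at most $d-2$. For $i\ge1$, Lemma 3(a) bounds $|S_{\mathbf w_i}|$ by $e_{\beta_i}$ times $d-1$ elementary functions. Since $(d-2)+(d-1)(m-1)=q$, (S1) bounds each term by $e_\beta\mathsf b_q(q+k)$ for the appropriate $k$.

It remains to count the terms. Read the letters of $\mathbf w_0,\dots,\mathbf w_{m-1}$ in order, and append $a_0$. The partial sums of the sizes first exceed $k'$ at the last letter, and this sequence determines $b$. These sequences form a prefix-free set with lengths at most $l+1$, so there are at most $\sigma^{l+1}$ of them.

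Given the sequence, we interleave at most $l$ letters with $m-1+g$ entries $d$ and $m-1$ separators. This gives the binomial coefficient in $U$. For $d=2$, the width bound forces $\mathbf w_0=\emptyset$, which removes one separator.

For $(g,k)=(1,1)$, the whole contribution is $(\varphi(d)-\mu(d))\psi_dc_{m,1}$, where $\varphi$ is Euler's function. The bound then follows from (S1) and (S2).

*Proof of (18) and (19).* Bound (18) follows from $|\psi_de_\beta|\le e_\beta\cdot e_\beta^{d-1}$.

If $s_\alpha$ occurs in $c_m^*$, then $\alpha_1\le m-2$. By (2) and (S2),
$$|[\mathcal Q_d]_i\,\psi_ds_\alpha|\le s_\alpha\cdot e_{\alpha'}^{d-1}\mathsf b_{d-1}(i),$$
with at most $q$ elementary factors on the right. Since $c_m^*\le c_m$, this gives the first sum in (19).

For each $0\le a\le m-2$ we have $|[\mathcal Q_d]_i\,\psi_dh_a|\le e_1^{da}\mathsf b_{d-1}(i)$, with at most $n-2$ factors. This gives the second sum.

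*Proof of (16).* Use (7) and (12). As above, each product in (7) is bounded by $e_\beta\mathsf b_q(q+1)$, provided one of its $m$ words is empty. The only other case is $\beta=(1^{m-1})$ with $\mathbf w_0=(d-1)$. There $\kappa_\beta=1$ by (4), and the product is $p_d^{m-1}p_{d-1}$.

By the Murnaghan–Nakayama rule and (S1), $|h_ap_b-h_{a+b}|\le e_2e_1^{a+b-2}$ for $a+b\ge2$. Also $|p_b|\le e_1^b$. Telescoping gives $|p_d^{m-1}p_{d-1}-h_{n-1}|\le m\,e_2e_1^{n-3}$. ∎

## 7. Proof of Proposition 5

Let $L_m(k)$ be the coefficient of $\mathsf b_q(q+k)$ in the $e$-expansion of $\Xi_m$. By Lemma 4,
$$\hat c_n\ge\sum_{g\ge0,\ k\ge1}L_m(k)\,c_{m,g}\mathsf b_q(q+k).\tag{20}$$
Put $T=\binom{n-1}2$. Then
$$L_m(1)=\sum_M\omega_M=T-(m-1)^2.$$
This equals $m(m-1)$ when $d=2$, and is at least $\frac79T$ when $d\ge3$.

Let $\rho$ be the geometric mean of $m+1,\dots,n-1$, so that $\rho^2\ge(m+1)(n-1)$. Since $\omega_M/M$ increases with $M$, the AM–GM inequality gives
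$$L_m(k)\ge\frac{\min(2,m)}{m+1}\binom{q}{k\bmod q}\rho^k.\tag{21}$$
For $k\ge2$ and $q\ge3$, log-concavity of binomial coefficients gives $\binom q{k\bmod q}\ge\binom q2^{(q-k)/(q-2)}$. Hence, for $q\ge5$ and $k\ge2$,
$$L_m(k)\ge L^*\xi^{k-2},\qquad L^*=\min(2,m)(n-1)\binom q2.\tag{22}$$
Here $\xi=\sqrt{(m+1)(n-1)}/2$ if $q\ge6$, and $\xi=\sqrt{(m+1)(n-1)}/2.16$ if $q=5$. In both cases $\xi\ge1$.

Note also that $R_n=0$ when $n$ is not squarefree, by (6).

### 7.1. Composite $n\ge8$, degree $n-1$

By (16) and (20), it suffices to show that
$$\sum_{d>1}\mu(d)^2\Bigl(\frac{2m-1}{T-(m-1)^2}+\frac mT\Bigr)\le1.$$
For $n=8,9,10,12$, the sum is less than $0.78,\ 0.32,\ 0.79,\ 0.80$ respectively.

For $n\ge14$, bound the terms with $d\ge3$ by summing over all integers $m\le n/3$. The total is at most
$$\frac{4(n-1)}{n(n-2)}+\frac1T\Bigl(\frac n2+\frac{n^2}7+\frac{n(n+3)}{18}\Bigr).$$
This decreases with $n$ and is less than $0.93$ at $n=14$.

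### 7.2. Composite $n\ge8$, degrees $\ge n$

Let $\eta_d$ be the supremum of $(U(g,k)+3\mu(d)^2)/L_m(k)$ over admissible pairs. When $m=1$ we omit the term $3\mu(d)^2$, and when $R_d=0$ we set $\eta_d=0$.

We have $\sum_{d>1}(m-1)\le n(n-2)/8$. By (20) and (22) with $m=1$, the second sums in (19) therefore total at most $\eta_0\hat c_n$, where
$$\eta_0=\frac{n}{4(n-1)(n-3)}.$$
By Lemma 6 and (20), it suffices to show that $\eta_0+\sum_{d>1}\eta_d\le1$.

**The divisor $d=2$.** The pair $(1,1)$ gives the ratio $5/(m(m-1))$. Let $U_k=\max_gU(g,k)$. Then $U_2=(2m-1)(m-1)$. Pascal's rule for $g\ge1$, and direct division for $g=0$, give
$$U_{k+1}\le\max\Bigl(3,\frac{2m-2+k}{k+1}\Bigr)U_k.\tag{23}$$

- If $m=4$, then $U_2=21$ and $U_3=56$. By (21), $L_4(2)\ge42$, and $L_4(k)\ge84\cdot5^{k-3}$ for $k\ge3$. So $\eta_2\le59/84$.
- If $m=5$, then $U_2=36$, and $U_k\le120\cdot3^{k-3}$ for $k\ge3$. By (21), $L_5(2)\ge108$, $L_5(3)\ge529$, and $L_5(k)\ge972\cdot7^{k-4}$ for $k\ge4$. So $\eta_2\le363/972$.
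- If $m\ge6$, the factor in (23) is at most $2m/3\le\xi$. So $\eta_2\le(U_2+3)/L^*$, where $L^*=(m-2)U_2$. This is $58/220$ for $m=6$, and at most $81/390$ for $m\ge7$.

**Divisors $d\ge3$ for $n=8,9$.** Here $q=5$, and we use $\binom ab\le2^{a-1}$.

- For $(n,d)=(8,4)$, we get $U(g,k)\le2^{k+3}$, $\xi>2$ and $L^*=140$. The pair $(1,1)$ gives $4/20$. So $\eta_4\le32/140$.
- For $(n,d)=(9,3)$, we get $U(g,k)\le8\cdot6^{(k+1)/2}$, $\xi>\sqrt6$ and $L^*=160$. The pair $(1,1)$ gives $6/24$. So $\eta_3\le121/160$.

**Divisors $d\ge3$ for $n\ge10$.** Put $x=\sigma(2m-1)$. Since $\binom{2m-2+g+l}{l}\le(2m-1)^l\binom{g+l}l$, for $k\ge2$ we have
$$U(g,k)\le\sigma\binom{g+l}{l}d^gx^l.$$
We first compare growth rates, using $\sigma\le d/2$.

- If $d\le4$, then $\delta=2$ and $n\ge12$. So $\xi^\delta\ge\frac{11}4(m+1)\ge x+d$.
- If $d\ge5$ and $m\ge2$, then $\delta\ge3$. So $\xi^\delta\ge(\frac34(n-1))^{3/2}\ge\frac54n\ge x+d$.
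- If $m=1$, then $\xi^\delta\ge(\frac{n-1}2)^{3/2}\ge x$.

For $g=0$ we have $l\le2+(k-2)/\delta$, so $U\le\sigma x^2\xi^{k-2}$.

For $g\ge1$ we have $x\ge3$ and $g+l\le1+(k-1)/\delta$. So
$$U\le\sigma(x+d)^{1+1/\delta}\xi^{k-2}\le\sigma(x^2+3d)\xi^{k-2}.$$
The last step is clear if $x+d\le3^\delta$. Otherwise $d\le2\delta$ forces $x\ge\max(6,3d/2)$, and then $(x+d)^{3/2}\le(5x/3)^{3/2}\le x^2$.

Therefore
$$\eta_d\le\max\Bigl(\frac{d+3\mu(d)^2}{L_m(1)},\ \frac{\sigma(x^2+3d)+3}{(n-1)q(q-1)}\Bigr)\quad(m\ge2),\qquad \eta_n\le\frac{\sigma^3}{(n-1)\binom{n-2}2}.\tag{24}$$
For $n=10$ and $n=12$ we use (24) directly.

For $n\ge14$, we claim that $(n-1)\eta_d\le2$ for $d\ne6$, and that $(n-1)\eta_6\le5$.

Multiplied by $n-1$, the first entry of the maximum is at most $\frac{(n-1)(n+6)}{n(n-3)}$ if $m=2$, and at most $\frac{6(n+9)}{7(n-2)}$ if $m\ge3$. Both are below $2$.

For the second entry, we have $q\ge9$, $q\ge2m-1$ and $d\le(q+3)/2$. Its numerator is bounded as follows.

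- If $d$ is a prime power, then $\sigma=1$. The numerator is at most $q^2+\frac32(q+3)+3\le2q(q-1)$.
- If $d=6$, the numerator is $27(2m-1)^2+57\le5(5m-1)(5m-2)=5q(q-1)$.
- Otherwise $d\ge10$, and we have $\sigma\le d/3$ and $\sigma^3\le0.41(d-1)^2$. (Check $d=10$ and $d=30$. Each further prime factor multiplies $\sigma$ by at most $15/7$, and the least possible $d$ by at least $7$.) Since $(d-1)(2m-1)\le2q-7$, the numerator is at most $0.41(2q-7)^2+\frac14(q+3)^2+3\le2q(q-1)$.

For $m=1$, use $\sigma^3\le0.41(n-1)^2\le(n-2)(n-3)$. This proves the claim.

There are at most $3+n/6$ divisors $d\ge3$. So for $n\ge24$,
$$\sum_{d\ge3}\eta_d\le\frac{n/3+9}{n-1}<\frac34.$$
For $14\le n\le23$ there are at most four such divisors, and $6\mid n$ only for $n=18$. The sum is then at most $\max(8/13,11/17)<3/4$.

The table collects these upper bounds. Every total is less than $1$, as required.

| $n$ | $\eta_0$ | $\eta_2$ | $\sum_{d\ge3}\eta_d$ | total |
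|---|---|---|---|---|
| $8$ | $.058$ | $.703$ | $.229$ | $.990$ |
| $9$ | $.047$ | none | $.757$ | $.804$ |
| $10$ | $.040$ | $.374$ | $.229+.108$ | $.751$ |
| $12$ | $.031$ | $.264$ | $.133+.079+.379$ | $.886$ |
| $\ge14$ | $.025$ | $.208$ | $.750$ | $.983$ |

### 7.3. Prime $n$

Here $u=0$ and $v_0=\mathcal Q_{n-1}$. For $n=2$ this gives $R_2=0$. For $n\ge3$, (21) gives $L_1(k)\ge1$. By (2) and (20), $R_n\le\sum_{N\ge n-1}\mathsf b_{n-2}(N)\le\hat c_n$.

### 7.4. The case $n=4$

Only $d=2$ contributes. We have $u=\nabla$, $v_g=2^gE_{2,g+1}$ and $\tau_g=-\psi_2e_{g+1}$. By Lemma 3,
$$R_2\le\sum_{N\ge3}e_N+\sum_{a\ge b\ge1,\ a\ge2}2^{b-1}\binom ab e_ae_b+2\sum_{b\ge2}e_b^2.$$
Expanding $\log F$ shows that $c_4^*$ is the part of degree $\ge3$ of $\frac16\bigl(G(2)G(3)-4G(2)-3G(1)\bigr)$. Its coefficients of $e_N$ are nonnegative, so
$$c_4^*\ge\sum_{a>b\ge1}6^{b-1}(3^{a-b}+2^{a-b})e_ae_b+\sum_{b\ge2}6^{b-1}e_b^2.$$
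Now use $\binom ab\le3^{a-1}$, $e_N\le e_{N-1}e_1$, and $2^{b-1}+2\le6^{b-1}$ for $b\ge2$.

### 7.5. The case $n=6$

Equation (4) gives $c_{3,0}=e_1^2+e_2$ and $c_{3,1}=3e_2e_1+3e_3$.

**Degree 5.** The lowest-degree part of (4) is $Y=yG(Y)$. Lagrange inversion gives $c_{6,0}=\frac16[x^5]G(x)^6$. By (7), up to sign,
$$[w_2]_5=\tfrac92p_2^2p_1-\tfrac32p_4p_1-3p_3p_2+p_5,\qquad [w_3]_5=2p_3p_2-p_5,\qquad [w_6]_5=p_5.$$
By (12), $s_{(5)}$ does not occur in any $R_d$. The other Schur coefficients are:

| $\alpha$ | $41$ | $32$ | $311$ | $221$ | $2111$ | $1^5$ |
|---|---|---|---|---|---|---|
| $R_2+R_3+R_6$ | 4 | 5 | 10 | 8 | 8 | 14 |
| $c_6^*$ | 14 | 35 | 56 | 70 | 84 | 42 |

**Estimates for degrees $N\ge6$.** The right side of (8) is $e$-positive. Let $\Lambda_N$ be its coefficient of $\mathsf b_4(N)$. Then
$$(\Lambda_6,\dots,\Lambda_{12})=(65,\,150,\,119,\,1676,\,8514,\,18476,\,14399),\qquad \Lambda_{N+4}\ge120\Lambda_N.$$
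In particular $\Lambda_N\ge2.4\cdot2^N$ for $N\ge9$.

For $d=3$ we have $u=\mathcal Q_3$. So (2), (17) and (18) give
$$[R_3]_N\le(r_N+1+2\cdot\mathbf 1_{6\mid N})\,\mathsf b_4(N),\qquad [R_6]_N\le3^{\lfloor N/3\rfloor+1}\mathsf b_4(N).$$
Here $r_N=\sum_gU(g,N-4-g)$, computed for $d=3$. It is the coefficient of $y^N$ in
$$\frac{y^3(1+y)}{(1-y^2)^2(1-y^2-3y^3)}.$$
Thus $(r_6,r_7,r_8)=(6,9,18)$. Evaluating at $y=1/2$ shows that $r_N\le2^N$.

**Degree 6.** We count multiples of $\mathsf b_4(6)$.

- For $d=2$, (17) bounds $v_0$ by $20$ copies, and (19) bounds $u$ by $10$ copies.
- For $d=2$, the terms $v_1$ and $\tau_1$ contribute $4|\psi_2c_{3,1}|\le12\,\mathsf b_4(6)+12e_3^2$.
- $R_3$ contributes at most $9$ copies.
- $R_6$ contributes at most $11$ copies. Indeed, in the proof of (17), exactly $11$ sequences in $\{3,4,5\}$ have sum first exceeding $6$ at the last term.

The total is at most $62\,\mathsf b_4(6)+12e_3e_1^3$. By (8), $\hat c_6\ge65\,\mathsf b_4(6)+50e_3e_1^3$.

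**Degrees $N\ge7$.** We first show that the contributions to $R_2$, apart from the second sum in (19), total at most $\frac12c_3\Xi_3\le\frac12\hat c_6$. Only $k\ge2$ occurs.

For $k\ge3$, we have $U_3=30$, so $U_k\le30\cdot3^{k-3}$ by (23). By (21), $L_3(3)\ge89$ and $L_3(k)\ge\frac1220^{k/2}$. Hence $U_k+3\le\frac12L_3(k)$.

For $k=2$, we have $U(g,2)\le10$, and no $\tau_g$ with $g$ odd contributes. In the proof of (17), each term is bounded by $e_\beta e_ae_b$, where $a$ and $b$ are the lengths of $\mathbf w_1$ and $\mathbf w_2$, and $a+b=4$. The terms with $a=b=2$ have total weight at most $2^g\binom2{\beta_1}\binom2{\beta_2}\le4$. Including $u$, we obtain the bound $c_{3,g}(5e_2^2+10e_3e_1)$. This suffices, since $[\Xi_3]_4=10e_2^2+28e_3e_1$.

What remains is $2\,\mathsf b_4(N)+[R_3+R_6]_N$. It is at most $39\,\mathsf b_4(7)$ for $N=7$, at most $48\,\mathsf b_4(8)$ for $N=8$, and at most $1.2\cdot2^N\mathsf b_4(N)$ for $N\ge9$. In each case this is at most $\frac12\Lambda_N\mathsf b_4(N)\le\frac12[\hat c_6]_N$.

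Since $\hat c_n\le c_n^*$, this completes the proof of Proposition 5, and hence of Theorems 1 and 2. ∎
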